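\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\def\O{\mathcal{O}}
\def\L{\mathcal{L}}
\def\R{\mathcal{R}}
\def\V{\mathcal{V}}
\def\F{\mathcal{F}}
\def\fF{\mathfrak{F}}
\def\fm{\mathfrak{m}}
\def\fg{\mathfrak{g}}
\def\fo{\mathfrak{o}}
\def\bO{\mathbf{O}}
\def\bS{\mathbf{S}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\NN{\mathbb{N}}
\def\la{\lambda}
\def\al{\alpha}
\def\St{\mathrm{St}}
\def\Cone{\mathcal{C}\mathit{one}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Dist}{Dist}
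\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}

\title{Classification of spherical embeddings over general base schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X^0$ be any spherical homogeneous space under a reductive group scheme. We prove that its simple embeddings are represented by a locally quasi-finite algebraic space whose geometric points are the colored cones, and its affine embeddings by an open subscheme of this space. Over a locally noetherian base, all embeddings are classified by fans in this space. We give equations for the space in characteristic zero, and we show that it is \'etale locally constant for a class of homogeneous spaces containing the groups, which recovers Chi's classification of reductive monoids. In general the colored fans of the fibers do not determine an embedding.
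\end{abstract}
\maketitle

\section{Introduction}
This article classifies the equivariant embeddings of a spherical homogeneous space over a general base. Chi \cite[Theorem 5.3]{Chi}, building on work with Jacques, proved that the rigidified reductive monoids with unit group $H$ are represented by an \'etale locally constant scheme of Weyl cones. These monoids are the affine embeddings of the $H\times H$-space $H$, and \cite[\S1.4]{Chi} asks for a classification of spherical embeddings over general base schemes. We treat all embeddings, affine or not, of all spherical homogeneous spaces.

\subsection{Main results}
Let $G$ be a reductive group scheme over a scheme $S$ and let $X^0$ be a spherical homogeneous $G$-space. We assume nothing about the residue characteristics or the stabilizers. The weight lattice, the valuation cone and the colors may vary from fiber to fiber.

One would expect an embedding to be the same thing as a continuous family of colored fans. This is false, even for a constant family in characteristic zero (\S\ref{sec:quadric}). The correct statement is Theorem \ref{thm:main}. The simple embeddings of $X^0$ form an algebraic space $\Cone(X^0)$, locally quasi-finite over $S$, whose geometric fibers have the colored cones as their points. The affine embeddings form an open subspace, which is a scheme. If $S$ is locally noetherian, the embeddings correspond bijectively to the fans in $\Cone(X^0)$. The last hypothesis is mild, because embeddings descend along noetherian approximations.

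We then compute $\Cone(X^0)$ in two situations.
\begin{itemize}
\item In characteristic zero, for every $X^0$, it is \'etale covered by explicit closed subschemes of products of double covers of $S$. There is one double cover for each ``exceptional'' simple root (Theorem \ref{thm:char0}). Consequently, over a normal integral base every affine embedding of the generic fiber extends uniquely, even if $X^0$ degenerates (Corollary \ref{cor:normal}).
\item If $X^0$ has good reduction, and either $S$ is reduced or a condition on roots holds, then the expected classification by families of colored fans is valid, over any $S$ (Theorem \ref{thm:good}). The affine embeddings of groups are a special case, and give \cite[Theorem 5.3]{Chi}.
\end{itemize}
In the remaining cases we construct an \'etale cover of $\Cone(X^0)$ by schemes of finite type, but we do not reduce their equations to a combinatorial formula. We do not classify the homogeneous spaces themselves.

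The main obstacle is that in positive characteristic the local structure theorem fails, and coordinate rings need not have good filtrations. We restore good filtrations by tensoring with the endomorphism algebra of a product of Steinberg modules. This bounds the degrees of the functions that occur in a deformation.

\subsection{Plan of the article}
Section \ref{sec:review} collects the results that we quote. Section \ref{sec:simple} builds embeddings from affine open subsets stable under a Borel subgroup, and Section \ref{sec:charts} parametrizes these subsets. The classification is proved in Section \ref{sec:main} and made explicit in Section \ref{sec:explicit}. Section \ref{sec:examples} contains the examples.

\subsection{General notations and conventions}
A \emph{trait} is a complete discrete valuation ring with algebraically closed residue field. For a local ring $(A,\fm,k)$ we put $A_n=A/\fm^{n+1}$. When $G$ is split, $B=TU$ is a Borel subgroup, $\Delta$ is the set of simple roots, and $\hgt$ is the height on the root lattice. For $I\subset\Delta$, the standard parabolic subgroup is $P_I\supset B$, its Levi subgroup is $M_I$, and $B_I^-\subset M_I$ is the Borel subgroup opposite to $B\cap M_I$. We write $\chi^\perp=\{\al\in\Delta:\langle\chi,\al^\vee\rangle=0\}$. The algebra of distributions is $\Dist(G)$, and $\partial_{\pm\al}$ ($\al\in\Delta$) are Chevalley generators of the Lie algebra $\fg$.

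\subsection{Related work}
Over algebraically closed fields the classification is due to Luna--Vust \cite{LV} and Knop \cite{Kn}, and over arbitrary fields to Huruguen \cite{Hu} and Wedhorn \cite{We}, whose definitions we use. Integral models and relative compactifications were constructed by Li \cite{Li} and Nath \cite{Na} for groups, and by Bao--Song \cite{BS} for symmetric spaces.

Several ideas are borrowed. Recovering an embedding from a subalgebra stable under the infinitesimal action goes back to \cite{LV}, and Lemma \ref{lem:reg} is a form of the Artin--Weil method that Li uses over $\ZZ$. Our parameter schemes are relatives of those of Alexeev--Brion \cite{AB}, and rest on the filtration of Grosshans \cite{Gr}. Lemma \ref{lem:St} is in the spirit of van der Kallen's finiteness theorem \cite{vdK}. Taking determinants in the endomorphisms of a Steinberg module is the device used in \cite{FK} to lift invariants. The example in \S\ref{sec:quadric} is an equivariant reading of Artin's space of simultaneous resolutions \cite{Ar}.

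\section{Review of spherical spaces}\label{sec:review}
\subsection{Embeddings}
A \emph{spherical $G$-space} is a separated, flat, finitely presented algebraic space over $S$ with a $G$-action, whose geometric fibers are normal varieties with a dense Borel orbit \cite{We}. We fix such a space $X^0$ with homogeneous geometric fibers. It is smooth over $S$. An \emph{embedding} is a spherical $G$-space $X$ with an equivariant open immersion $X^0\subset X$. If the geometric fibers are only required to be integral, we call $X$ a \emph{weak embedding}.

The subspace $X^0$ is universally schematically dense in $X$. Hence there is at most one morphism between two embeddings that is the identity on $X^0$, and the isomorphism classes of embeddings of $X^0_{S'}$ form an \'etale sheaf $\Emb(X^0)$ on $S$-schemes. Spherical spaces descend along filtered limits of affine schemes \cite[\S3]{We}. So this sheaf is limit preserving, and $(G,X^0)$ comes locally from a noetherian base.

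For two (weak) embeddings over a noetherian base, let $X\wedge X'$ be the largest open subspace of $X$ on which the identity of $X^0$ extends to an \'etale morphism to $X'$. This morphism is an open immersion, because its diagonal is open, closed and dense. By uniqueness of extensions and descent, the formation of $X\wedge X'$ commutes with smooth base change. The base change $G\to S$ then shows that $X\wedge X'$ is $G$-stable.

\'Etale locally on $S$ the group $G$ is split. The open $B$-orbits of the fibers then form an open subspace $\Omega\subset X^0$ \cite[\S3]{We}, and we may assume that it has a section. The stabilizer $K\subset B$ of this section is closed and flat, and $\Omega=B/K$. Thus $\O(\Omega)=\O(B)^K\subset\O(B)$. We make these choices whenever $B$ appears.

We have $\O(B)=\bigoplus_\la\O(U)f_\la$, where $\O(U)=\O(B/T)$ and $f_\la(ut)=\la(t)^{-1}$. The function $f_\la$ is a $B$-eigenvector of weight $\la$.

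\subsection{The case of an algebraically closed field}\label{sec:LV}
Here $\Omega$ is affine. Let $\Lambda=\{\la:f_\la\in\O(\Omega)\}$. The $G$-invariant valuations form a cone $\V$ in $\Lambda^\vee_\QQ$, and the \emph{colors} are the $B$-stable prime divisors of $X^0$. We use the following results of \cite[\S\S1--4, \S6]{Kn}. Colored cones and fans are always strictly convex.
\begin{itemize}
\item Embeddings correspond to colored fans, with one cone for each orbit. A colored cone $c=(\mathcal C,\F)$ gives an embedding $X_c$ with a single closed orbit. Whether $X_c$ is affine, and whether $X_c$ maps to $X_{c'}$, depend only on the combinatorial data.
\item Removing from $X_c$ the closures of the colors outside $\F$ leaves an affine open $W_c$ that meets every orbit. The ring $\O(W_c)$ consists of the functions on $\Omega$ that are regular along $\F$ and along the $G$-stable prime divisors. Its $B$-eigenvectors are the multiples of the $f_\la$ with $\la\in\mathcal C^\vee\cap\Lambda$. For a colored face $c'$, the open $W_{c'}$ is obtained by inverting one such $f_\la$. A morphism $X_c\to X_{c'}$ that matches the closed orbits maps $W_c$ into $W_{c'}$.
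\item Let $s$ be a $B$-eigensection of a linearized line bundle on $X^0$. Let $f\in\O(\Omega)$ be nonzero with $fs$ regular, and let $M$ be the $G$-module generated by $fs$. Then
\begin{equation}\label{eq:val}
v(f)=\min\{v(\la)/n:\ n\ge1,\ f_\la s^n\in M^n\}\qquad(v\in\V).
\end{equation}
\end{itemize}

\subsection{Invariants and good filtrations}\label{sec:good}
We use two results over a trait. First, on a normal $G$-scheme of finite type, some power of every line bundle is linearizable \cite[Theorem 1.6]{Su}. The same holds over a field. Second, $G$ is \emph{power reductive} \cite{FK}: if $\R\to\R'$ is a surjection of commutative $G$-algebras, then every invariant of $\R'$ has a power that lifts to an invariant of $\R$. Since $\R^U=(\R\otimes\O(G/U))^G$, the same holds for $B$-eigenvectors.

Put $\nabla_I(\la)=\ind_{B_I^-}^{P_I}\la$ and $\nabla=\nabla_\Delta$. This module is nonzero exactly when $\la$ is $I$-dominant. It is defined over $\ZZ$, commutes with base change, and is identified by restriction to $B$ with a direct summand of $\O(U)f_\la$. The ring $\nabla_I(0)=\O(P_I/M_I)$ is a polynomial ring, over which $\nabla_I(\la)$ is generated by $\ind_{B_I^-}^{M_I}\la$. For $I$-dominant $\la,\chi$ we have $\nabla_I(\la)\nabla_I(\chi)=\nabla_I(\la+\chi)$ \cite[II.14.20]{Ja}. Restricting to the nonvanishing locus of $f_\chi$ in $P_I/B_I^-$ gives, for every $\la$,
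\begin{equation}\label{eq:loc}
\textstyle\bigcup_n\nabla_I(\la+n\chi)f_\chi^{-n}=\nabla_{I\cap\chi^\perp}(\la).
\end{equation}

Let $M$ be a $B$-module over a ring. Let $M_{\le d}$ be the submodule killed by all weight vectors of $\Dist(U)$ of height $>d$. We call $d$ the \emph{degree}. The coaction gives an injective \emph{symbol map}
\[\gr M\hookrightarrow\textstyle\bigoplus_\la M^U_\la\otimes\O(U)f_\la .\]
On $\O(B)$ this filtration comes from the grading in which a vector of weight $\mu$ in $\O(U)f_\la$ has degree $\hgt(\la-\mu)$, and the symbol is the leading form. The weight spaces of $\O(B)_{\le d}$ are finite free. We call the weight spaces of the $M_{\le d}$ the \emph{pieces} of $M$.

\begin{lem}\label{lem:upper}
If $M$ is a $P_I$-module, then $\gr M\subset\bigoplus_\la M^U_\la\otimes\nabla_I(\la)$.
\end{lem}
\begin{proof}
Let $f$ have weight $\mu$ and degree $d$. The weights $\nu$ of $M'=\Dist(P_I)f=\Dist(B_I^-)\Dist(U)f$ satisfy $\hgt(\nu-\mu)\le d$. If $\hgt(\la-\mu)=d$, then $M'_\la\subset M^U$ and the projection $M'\to M'_\la$ is $B_I^-$-equivariant. Frobenius reciprocity gives a map $M'\to M'_\la\otimes\nabla_I(\la)$, which sends $f$ to the $\la$-component of its symbol.
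\end{proof}

We call $M$ \emph{$I$-good} if equality holds. For a $G$-module over a field, $\gr M$ is the graded module of the Grosshans filtration, and $\Delta$-good means having a good filtration \cite{Gr}. Tensor products and restrictions to Levi subgroups preserve good filtrations \cite{Ma}.

Let $\R$ be a finitely generated commutative $G$-algebra over a field. Then $\R^U$ is finitely generated, and $(E\otimes\R)^U$ is a finite $\R^U$-module for every finite-dimensional $G$-module $E$. In characteristic $p$, every element of $\bigoplus_\la\R^U_\la\otimes\nabla(\la)$ has a $p^r$-th power in $\gr\R$ for some $r$. For these facts see \cite{Gr,Ma,FK}.

\section{Simple embeddings}\label{sec:simple}
\begin{defi}
An embedding $X$ is \emph{simple} if, \'etale locally on the base, $X=GW$ for a $B$-stable open $W$ that is affine over the base. We let $\Cone(X^0)\subset\Emb(X^0)$ be the subsheaf of simple embeddings.
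\end{defi}

\begin{lem}\label{lem:reg}
Let $S=\Spec A$ be noetherian. Let $W=\Spec C$ be a flat $A$-scheme of finite type with integral geometric fibers that contains $\Omega$ as an open subscheme. Suppose that $C\subset\O(\Omega)$ is stable under $B$ and $\Dist(G)$. Then there is a unique weak embedding $X_C$ that contains $W$ as an open subspace and satisfies $GW=X_C$. Its formation commutes with base change, and it is a simple embedding if the geometric fibers of $W$ are normal.
\end{lem}
\begin{proof}
The action on $X^0$ gives a rational map $a\colon G\times W\dashrightarrow W$. For $f\in C$, write $a^*f=\phi/\psi$ with $\psi$ a nonzerodivisor of $\O(G\times W)$. The Taylor coefficients of $a^*f$ along $1\times\Omega$ lie in $\Dist(G)f\subset C$. So $\psi$ divides $\phi$ in the completion along $1\times W$, and hence in the local rings along $1\times W$. Thus $a$ is defined near $1\times W$.

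Let $\mathcal U$ be the open set of $(g,w)$ such that $a$ is defined at $(g,w)$ and at $(g^{-1},gw)$. The domain of definition of a rational function commutes with flat pullback. Pulling $a$ back along $(h,g,w)\mapsto(hg,w)$, we see that $\mathcal U$ is closed under composition. So $\mathcal U\rightrightarrows W$ is a smooth groupoid, and
\[(gh,w)\sim(g,hw),\qquad(h,w)\in\mathcal U,\]
is a smooth equivalence relation on $G\times W$. Let $X_C$ be the quotient algebraic space \cite[Tag 04S6]{St}. The map $W\to X_C$ pulls back to $\mathcal U\subset G\times W$, so it is an open immersion. The image of $G\times\Omega$ is $X^0$. Flatness and the properties of the fibers descend from $G\times W$. Any two points with values in a trait can be moved into $W$ by a single element of $G$, so $X_C$ is separated.

In any weak embedding containing $W$, separatedness gives $\{(g,w):gw\in W\}=\mathcal U$. This proves uniqueness, and hence compatibility with base change.
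\end{proof}

\begin{lem}\label{lem:div}
Let $V$ be a trait or an algebraically closed field. Let $X$ be a normal, separated, flat $G$-space of finite type over $V$ with geometrically integral generic fiber, and let $W$ be an affine open with $GW=X$. Then $X$ is a scheme, and $W=X_s$ for a section $s$ of an ample linearized line bundle. If $W$ is $B$-stable, then $s$ is a $B$-eigenvector.
\end{lem}
\begin{proof}
Since $G(V)$ is dense in the fibers of $G$, the translates $gW$ with $g\in G(V)$ cover $X$. The complement of $W$ is a Weil divisor $\delta$. A multiple $n\delta$ is linearizable on the regular locus, so $g(n\delta)\sim n\delta$ for all $g\in G(V)$. Therefore $n\delta$ is Cartier, and the linearization extends to $X$ by normality. Take for $s$ the canonical section. Its translates show ampleness. If $\delta$ is $B$-stable, then $s$ is an eigenvector by Rosenlicht's description of the units on a product.
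\end{proof}

\begin{lem}\label{lem:conn}
Let $Y$ be a separated $G$-scheme of finite type over a trait $V$. Let $s$ be a $B$-eigensection of a linearized line bundle $\L$ such that $Y_s$ is affine and $\O(Y_s)^B=V$. Then $Z\cap Y_s$ is connected or empty for every closed $G$-stable subset $Z$.
\end{lem}
\begin{proof}
Give $Z$ its reduced structure, and let $\R'$ be the image of $\R=\bigoplus_nH^0(Y,\L^n)$ in $\bigoplus_nH^0(Z,\L^n)$. An idempotent $\iota$ of $\O(Z_s)=\R'[1/s]_0$ is $B$-invariant, so $\iota s^n$ is an eigenvector of $\R'$ for large $n$. By power reductivity, a power of $\iota$ lifts to $\O(Y_s)^B=V$. A quotient of $V$ has no nontrivial idempotents.
\end{proof}

\begin{cor}\label{cor:local}
Let $X=GW$ be a weak embedding over a noetherian local ring, with $W$ affine and $B$-stable. Then every nonempty closed $G$-stable subset $Z$ meets the closed fiber, and each geometric fiber has a single closed orbit.
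\end{cor}
\begin{proof}
After base change to a suitable trait and normalization, Lemma \ref{lem:div} applies. We have $\O(W)^B=V$ because $\O(W)\subset\O(B)$, and $W$ meets every orbit. Apply Lemma \ref{lem:conn} to the union of $Z$ and the closed fiber, and then to the union of two closed orbits of the closed fiber.
\end{proof}

\begin{lem}\label{lem:sep}
Let $X\supset X^0$ be a $G$-space of finite type over a noetherian scheme. Suppose that, \'etale locally on the base, $X$ is a union of open subspaces that are simple embeddings over open subsets of the base. If the geometric fibers of $X$ are separated, then $X$ is separated.
\end{lem}
\begin{proof}
By the valuative criterion we may assume that the base is a trait and that $X=X_1\cup X_2$, with $X_i=GW_i$ simple. Write $W_i=(X_i)_{s_i}$ as in Lemma \ref{lem:div}. Let $Y$ be the closure of $X_1\cap X_2$ in $X_1\times X_2$, and put $s=s_1\boxtimes s_2$. Then $Y_s$ is affine and $\O(Y_s)\subset\O(\Omega)$.

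As the fibers of $X$ are separated, the closed set $Z=Y\setminus(X_1\cap X_2)$ lies in the closed fiber $Y_k$ and is open there. If $Z$ is nonempty, then it meets $Y_s$, because it is $G$-stable. This disconnects $Y_k\cap Y_s$, contrary to Lemma \ref{lem:conn}.
\end{proof}

\section{Schemes of charts}\label{sec:charts}
\subsection{Tensoring with Steinberg modules}
\begin{lem}\label{lem:St}
Let $\R$ be a finitely generated commutative $G$-algebra over an algebraically closed field. There is a $G$-algebra $E=\End(N)$, where $N\ne0$ is a finite free module over $\ZZ$ for a central cover of $G$, such that $E\otimes\R$ has a good filtration. In characteristic zero one can take $E=\ZZ$.
\end{lem}
\begin{proof}
Let the characteristic be $p>0$, and replace $G$ by a cover that is the product of a torus and a simply connected group. Call a module $M$ \emph{stably good} if $N\otimes M$ has a good filtration for some tensor product $N$ of Steinberg modules $\St_r$. Such an $N$ is self-dual and lifts to $\ZZ$, and the center acts on it by a character. So it suffices to show that $\R$ is stably good.

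We may always enlarge $N$. Hence finite sums of stably good modules are stably good. So is a module with an exhaustive $\NN$-filtration whose graded module is stably good. A finite-dimensional $M$ is stably good, because $\St_r\otimes M=\ind_{B^-}^G((p^r-1)\rho\otimes M)$ is induced from dominant weights when $r$ is large.

Let $\la_1,\dots,\la_m$ be the weights of generators of $\R^U$. The algebra $\bS=\bigoplus_{n\in\NN^m}\nabla(\sum n_i\la_i)$ is finitely generated and maps onto $\bigoplus\R^U_\la\otimes\nabla(\la)$. For some $q=p^r$, its subalgebra $\bS^q$ of $q$-th powers maps into $\gr\R$. Thus $\gr\R$ is a subquotient of the finite $\bS^q$-module $\bS$. Filter it by the graded lexicographic order on $\NN^m$, and split the resulting graded module according to the degrees modulo $q$. We are reduced to the following claim: \emph{every finite $\NN^m$-graded module $M$ over the Frobenius twist $\bS^{(r)}\cong\bS^q$, with a compatible $G$-action, is stably good.}

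We use induction on $m$, the case $m=0$ being known. Let $Q\supset B^-$ be the parabolic subgroup attached to $\sum\la_i$, let $L$ be its Levi subgroup, and let $G_r$ be the Frobenius kernel. The module $M$ defines an equivariant coherent sheaf on $G/G_rQ$. By Serre's theorem there is a finite-dimensional $G_rQ$-module $F$ such that
\[M_n=\ind_{G_rQ}^G(F\otimes\nu_n),\qquad\nu_n=q\textstyle\sum n_i\la_i,\]
when all $n_i$ are large. We have $\St_r=\ind_{B^-}^{G_rB^-}(q-1)\rho=\ind_{B^-}^{G_rQ}(q-1)\rho$. So the tensor identity gives
\[\St_r\otimes M_n=\ind_Q^G(F'\otimes\nu_n),\qquad F'=\ind_{B^-}^Q((q-1)\rho\otimes F).\]

The restriction of $\St_{r'}$ to $L$ is tilting, and projective over $L_{r'}$. It is therefore a direct summand of the tensor product of the $r'$-th Steinberg module of $L$ with a tilting module \cite[II.E.8]{Ja}. So for large $r'$ the $L$-module $\St_{r'}\otimes F'$ has a good filtration. Filtering first by the characters of the center of $L$, we obtain a finite $Q$-filtration of it with quotients of the form $\ind_{B^-}^Q\mu$. When all $n_i$ are large, these $\mu+\nu_n$ are dominant. Kempf's vanishing theorem then shows that $\St_{r'}\otimes\St_r\otimes M_n$ has a good filtration.

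The remaining $M_n$ lie in finitely many slices $n_i=\text{const}$. Each slice is a finite module over the algebra defined by the other $m-1$ weights, so the induction applies.
\end{proof}

\subsection{Types}
For $E$ as above, we identify $E\otimes\O(B)$ with the algebra of maps $\phi\colon B\to E$. The change of variables $\phi(b)\mapsto b^{-1}\phi(b)$ makes the action on $E$ trivial and preserves products and determinants. Symbols will be taken in this second description.

\begin{defi}
A \emph{type} is a quadruple $\tau=(E,I,\Gamma,h)$. Here $E=\End(N)$ is as in Lemma \ref{lem:St}, $I\subset\Delta$, and $\Gamma$ is a finitely generated monoid of weights. The function $h$ is an $\NN$-valued function on the $I$-dominant weights, supported on finitely many translates of $\Gamma$. A $B$-stable $A$-subalgebra $C\subset\O(B_A)$ \emph{has type $\tau$} if
\[\gr(E\otimes C)=\textstyle\bigoplus_\la E_\la\otimes\nabla_I(\la),\]
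where $E_\la\subset E_A$ is a direct summand of rank $h(\la)$, and every geometric fiber of $E_\gamma$ contains an invertible matrix for $\gamma\in\Gamma$.
\end{defi}

The pieces of $E\otimes C$ are then direct summands of the pieces of $E\otimes\O(B_A)$. So $C$ and $\O(B_A)/C$ are projective $A$-modules, and the type is preserved by base change. Let $e$ be the rank of $N$. Taking the determinant of an invertible element of $E_\gamma$, after a faithfully flat base change, we get
\begin{equation}\label{eq:det}
f_\gamma\in C\qquad\text{for all }\gamma\in e\Gamma.
\end{equation}

\begin{prop}\label{prop:sub}
Subalgebras of type $\tau$ are finitely generated. They are represented by a separated scheme $\Sub_\tau$ of finite type over $\ZZ$.
\end{prop}
\begin{proof}
By \eqref{eq:det}, we have $1\in E_\gamma$ and $E_\la\subset E_{\la+\gamma}$ for $\gamma\in e\Gamma$. Apply Dickson's lemma to the level sets of $h$. We get a finite set $\Sigma$ such that every $\la$ in the support of $h$ lies in $\la'+e\Gamma$ for some $\la'\in\Sigma$ with $h(\la')=h(\la)$. Then $E_\la=E_{\la'}$. So the family $(E_\la)$ varies in a locally closed subscheme $Y$ of a finite product of Grassmannians. Moreover, $\gr(E\otimes C)$ is generated as an algebra by finitely many pieces that depend only on $\tau$. Hence $E\otimes C$ is finitely generated, and so is $C$.

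Locally on $Y$, choose a homogeneous basis $(b_i)$ of $\bigoplus E_\la\otimes\nabla_I(\la)$ and a homogeneous complement in $E\otimes\O(B)$. A $T$-stable submodule with this graded module has a unique basis $(b_i+n_i)$ in which $n_i$ lies in the complement and has the same weight as $b_i$ and smaller degree. The coefficients of the $n_i$ are coordinates on an infinite-dimensional affine space.

The submodules $E\otimes C$ are the $B$-stable subalgebras containing the original copy of $E\otimes1$. These conditions are closed, because the quotient by the submodule is free. Finitely many $b_i$ generate the graded algebra. By induction on the degree, all coordinates on this closed subscheme are polynomials in the coefficients of the corresponding $n_i$.
\end{proof}

\begin{lem}\label{lem:type}
Let $W$ be a nonempty $B$-stable affine open in an embedding over an algebraically closed field, and let $C=\O(W)$.
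\begin{enumerate}
\item The ring $C$ has a type in which $\Gamma$ is the weight monoid of $C^U$ and $P_I$ is the stabilizer of $W$. In characteristic zero one can take $E=\ZZ$.
\item If $C$ has any type $(E,I,\Gamma,h)$, then $W$ is $P_I$-stable.
\end{enumerate}
\end{lem}
\begin{proof}
Write $W=(GW)_s$ as in Lemma \ref{lem:div}, with $s$ of weight $\chi$. The stabilizer of $W$ is $P_{\chi^\perp}$.

(1) We have $C=\R[1/s]_0$ for a finitely generated graded $G$-subalgebra $\R$ of the ring of sections. Choose $E$ for $\R$ by Lemma \ref{lem:St}. By \eqref{eq:loc}, the module $E\otimes C=\bigcup_n(E\otimes\R_n)s^{-n}$ is $\chi^\perp$-good. The finiteness of $\Gamma$ and of the support of $h$ modulo $\Gamma$ follows from \S\ref{sec:good}.

(2) Let $\al\in I$ and $n=\langle\chi,\al^\vee\rangle$. The function $(\partial_{-\al}^{(n)}s)/s$ lies in $C$ and has weight $-n\al$ and degree $n$. Its symbol therefore lies in $\nabla_I(0)$. This forces $n=0$.
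\end{proof}

\begin{lem}\label{lem:lift}
Let $(A,\fm,k)$ be an Artin local ring, and let $M$ be an $A$-flat $P_I$-module such that $M_k$ is $I$-good. Then $M$ is $I$-good, and $M_{\le d}\to(M_{A'})_{\le d}$ is surjective for every quotient $A'$ of $A$. If $C\subset\O(B_A)$ is the ring of a flat $P_I$-scheme containing $\Omega$ as a fiberwise dense open, and $C_k$ has type $\tau=(E,I,\Gamma,h)$, then $C$ has type $\tau$.
\end{lem}
\begin{proof}
By induction on the length, we may take $A'=A/\epsilon$ with $\epsilon A\cong k$, so that $\epsilon M\cong M_k$. Let $f'\in M_{A'}$ be a weight vector of degree $d$, and let $f$ be a weight vector lifting it. Suppose that $f$ has degree $>d$. Its symbol lies in $\bigoplus M^U_\la\otimes\nabla_I(\la)$ by Lemma \ref{lem:upper}, and it vanishes modulo $\epsilon$. So it lies in $\bigoplus(\epsilon M)^U_\la\otimes\nabla_I(\la)=\gr(\epsilon M)$, and we can lower the degree of $f$ by subtracting an element of $\epsilon M$. Therefore
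\[0\to\gr M_k\to\gr M\to\gr M_{A'}\to0\]
is exact. Its part of degree $0$ is the corresponding sequence of $U$-invariants, so $M$ is $I$-good by the five lemma.

For $M=E\otimes C$, the module $E_\la$ has length $h(\la)\cdot\mathrm{length}(A)$ and maps onto a subspace of $E_k$ of dimension $h(\la)$. It is therefore a direct summand of rank $h(\la)$.
\end{proof}

\subsection{The open Borel orbit}
The next result replaces the local structure theorem.

\begin{prop}\label{prop:omega}
Locally on $S$ we have $\Omega=\Spec R$, where $R\subset\O(B)$ has a type. One can take any type of the geometric fiber at a given point.
\end{prop}
\begin{proof}
By noetherian approximation, Proposition \ref{prop:sub} and faithfully flat descent, we may assume that $S=\Spec A$, where $A$ is complete noetherian local with algebraically closed residue field $k$. By Lemmas \ref{lem:type} and \ref{lem:lift}, the rings $\O(\Omega_{A_n})$ have a common type $\tau$. They define a point $R\in\Sub_\tau(A)$. As $\O(B)/R$ is projective,
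\[R=\{f\in\O(B):\ f\bmod\fm^{n+1}\in\O(\Omega_{A_n})\text{ for all }n\}.\]
In particular $\O(\Omega)=\O(B)^K\subset R$.

\emph{Step 1: If $A$ is a trait, then $\O(\Omega)=R$.} In this case $X^0$ is a scheme \cite[Th\'eor\`eme 4.C]{An}. By Lemma \ref{lem:div} it is equivariantly an open subscheme of $\Proj\R$, for a flat, finitely generated graded $G$-algebra $\R$ with $\R_0=A$. The ideal of the complement of $\Omega_k$ in $(\R_k)_{\mathrm{red}}$ contains a homogeneous $B$-eigenvector of positive degree. A power of it lifts to an eigenvector $s\in\R$. Then $R'=\R[1/s]_0$ is contained in $\O(\Omega)$, and $R'\otimes k=\O(\Omega_k)$.

Choose $E'$ for $\R_k$ by Lemma \ref{lem:St}. By Lemma \ref{lem:lift} and completeness, each piece of $E'\otimes\R$ maps onto the corresponding piece of $E'\otimes\R_k$. Hence each piece of $E'\otimes R'$ maps onto the corresponding piece of $E'\otimes\O(\Omega_k)$. The piece of $E'\otimes R$ is finite and saturated, so its reduction injects into the same space. Nakayama's lemma gives $R'=R$.

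\emph{Step 2: If $A$ is a trait, then every component of the generic fiber $K_\eta$ specializes to the closed fiber.} Enlarging $A$, we may assume that these components are geometrically connected. A component specializes exactly when it has a point over the integral closure of $A$ in $\kappa(\bar\eta)$. So removing the other components from $K$ leaves an open subgroup $K'$ with the same reductions modulo all $\fm^n$. By Step 1, $\O(B)^{K'}\subset R=\O(B)^K$. Both $B_\eta/K'_\eta$ and $B_\eta/K_\eta$ are affine, because $B$ is solvable. Hence $K'=K$.

\emph{Step 3: The general case.} The scheme $B\times K$ is flat with Cohen--Macaulay fibers, so its associated points are generic points of fibers. By Step 2, applied after base change to traits, they all specialize to the closed fiber. By Krull's theorem $\O(B\times K)$ is $\fm$-adically separated. It follows that $R\subset\O(B)^K$, and we get a morphism $\Omega\to\Spec R$. The formation of $R$ commutes with local base change to a trait, so Step 1 shows that this morphism is an isomorphism on every geometric fiber. Both sides are flat and of finite type, so it is an isomorphism.
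\end{proof}

\subsection{Charts}
From now on, in local arguments, $\Omega=\Spec R$ is as in Proposition \ref{prop:omega} and $S$ is noetherian. For a type $\tau$, let $f_\tau=f_\gamma$, where $\gamma\in e\Gamma$ is a fixed element in the relative interior of the cone spanned by $\Gamma$.

\begin{defi}
A \emph{chart of type $\tau$} over $A$ is a $\Dist(G)$-stable subalgebra $C\subset R_A$ of type $\tau$, with normal geometric fibers, such that $C[1/f_\tau]=R_A$.
\end{defi}

The ring $\O(W)$ of Lemma \ref{lem:type}(1) is a chart, because the ideal of $W\setminus\Omega$ contains a $B$-eigenvector. Conversely, every chart $C$ gives a simple embedding $X_C$ by Lemma \ref{lem:reg}. For non-noetherian $A$ we define $X_C$ by base change from the following scheme.

\begin{prop}\label{prop:ch}
Charts of type $\tau$ are represented by a separated, quasi-finite $S$-scheme $\Ch_\tau$ of finite type.
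\end{prop}
\begin{proof}
The quotients of $\O(B)$ by $R$, by $C$ and by $C[1/f_\tau]$ are projective and commute with base change. For the last one, note that each piece of $E\otimes C[1/f_\tau]$ is an increasing union of direct summands of a finite free module. So all conditions except normality define a closed subscheme of $\Sub_\tau\times S$. Over this subscheme we have a weak embedding $X_C$.

The locus of the base where the geometric fibers are normal is constructible. The locus in $X_C$ where the fibers are not geometrically normal is closed and $G$-stable \cite[9.9.5, 12.1.6]{EGA}. By Corollary \ref{cor:local}, the first locus is stable under generization, so it is open.

Over an algebraically closed field there are countably many colored cones, and each $X_c$ has finitely many $B$-stable opens. So $\Ch_\tau$ has countably many points in any such field, and its fibers are finite.
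\end{proof}

\begin{prop}\label{prop:key}
Let $X$ be an embedding over a strictly henselian local ring $A$. Let $W_0$ be a $B$-stable affine open of the geometric closed fiber whose ring is a chart of type $\tau$. Then there is a unique $C\in\Ch_\tau(A)$ that lifts $\O(W_0)$ and is such that $X_C$ is an open subspace of $X$. If $X$ is simple and $W_0$ meets every orbit, then $X_C=X$.
\end{prop}
\begin{proof}
By a limit argument we may assume that $A$ is the strict henselization of a finitely generated $\ZZ$-algebra at a prime. The set $W_0$ defines an affine open $\Spec C_n\subset X_{A_n}$, which is $P_I$-stable by Lemma \ref{lem:type}(2). By Lemma \ref{lem:lift}, $C_n\in\Ch_\tau(A_n)$. Any solution $C$ reduces to $C_n$ for all $n$, which proves uniqueness.

The $C_n$ define a point $C\in\Ch_\tau(\hat A)$. Suppose first that $A=\hat A$. Let $\O$ be the strict local ring of $X$ at a point of $W_0$, and let $f\in C$. We can write $f=\phi/\psi$ with $\phi,\psi\in\O$ and $\psi\notin\fm\O$, so that $\psi$ is a nonzerodivisor modulo every $\fm^n$. Since $f$ is regular modulo $\fm^n$, we have $\phi\in\psi\O+\fm^n\O$ for all $n$. Hence $f\in\O$.

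We thus obtain a morphism from a neighborhood of $W_0$ in $X$ to $\Spec C$. It is the identity on $W_0$, so it is \'etale there by the fiber criterion. Therefore $X_C\wedge X$ contains $W_0$. Being $G$-stable, it contains the closed fiber of $X_C$, and it equals $X_C$ by Corollary \ref{cor:local}.

In general, the functor of charts $C$ with $X_C$ open in $X$ is limit preserving. By Artin approximation \cite[Tag 07QY]{St}, it has an $A$-point that agrees modulo $\fm$ with the $\hat A$-point just found. The last assertion follows from Corollary \ref{cor:local}.
\end{proof}

\section{The general classification theorem}\label{sec:main}
Let $A$ be strictly henselian and noetherian. A \emph{colored cone over $A$} is an element $c\in\Cone(X^0)(A)$, and we write $X_c$ for its embedding. By Corollary \ref{cor:local}, its geometric closed fiber is given by an ordinary colored cone $\bar c$. By Proposition \ref{prop:key}, we have $X_c=X_{C_c}$ for a unique chart $C_c$ lifting $\O(W_{\bar c})$. This chart does not depend on the chosen type, because it is determined modulo each $\fm^n$.

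Thus, once we fix a type $\tau$ for $W_{\bar c}$, \emph{the colored cones over $A$ lifting $\bar c$ are the $A$-points of $\Ch_\tau$ through the point $W_{\bar c}$}. Each colored face of $\bar c$ has a unique lift whose embedding is open in $X_c$. Its chart is $C_c[1/f_\gamma]$ for a suitable $\gamma\in e\Gamma$. We call these lifts the \emph{faces} of $c$.

\begin{defi}
Let $S$ be locally noetherian. A \emph{colored fan over $S$} is a subsheaf $\fF$ of the restriction of $\Cone(X^0)$ to the small \'etale site of $S$, with the following two properties.
\begin{enumerate}
\item[(a)] Each stalk $\fF_{\bar s}$ is closed under taking faces, and $c\mapsto\bar c$ maps it bijectively onto a colored fan of $X^0_{\bar s}$.
\item[(b)] Locally on $S$ there are finitely many sections $c_i\in\fF(S_i)$, with $S_i$ \'etale and of finite type over $S$, such that every element of every stalk is a face of a germ of some $c_i$.
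\end{enumerate}
\end{defi}

\begin{theo}\label{thm:main}
Let $G$ be a reductive group scheme over a scheme $S$, and let $X^0$ be a spherical homogeneous $G$-space.
\begin{enumerate}
\item The sheaf $\Cone(X^0)$ is an algebraic space, locally quasi-finite and locally of finite presentation over $S$. Its points over a geometric point $\bar s$ are the colored cones of $X^0_{\bar s}$. \'Etale locally on $S$, the map $\coprod_\tau\Ch_\tau\to\Cone(X^0)$ is \'etale and surjective.
\item The affine embeddings of $X^0$ are represented by an open subspace of $\Cone(X^0)$, which is a scheme separated over $S$.
\item Let $S$ be locally noetherian. For an embedding $X$, let $\fF(X)$ be the sheaf of those $c$ for which $X_c$ is open in $X$. Then $X\mapsto\fF(X)$ is a bijection from isomorphism classes of embeddings to colored fans over $S$.
\item In the situation of \textup{(3)}, there is a morphism $X\to X'$ if and only if for every $\bar s$ and every $c\in\fF(X)_{\bar s}$ there is $c'\in\fF(X')_{\bar s}$ with $C_{c'}\subset C_c$.
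\end{enumerate}
\end{theo}
\begin{proof}
All assertions are \'etale local on $S$, and (1) and (2) are stable under base change. So we may work in the noetherian setting of Section \ref{sec:charts}.

\emph{Step 1: Representability.} Let $X$ be a simple embedding over a scheme $S'$ of finite type over $S$, and let $F$ be the fiber product of $S'$ and $\coprod\Ch_\tau$ over $\Cone(X^0)$. It is a limit preserving \'etale sheaf. Let $A$ be a strictly henselian local ring over $S'$. By Proposition \ref{prop:key}, $F(A)$ is the set of pairs $(\tau,W_0)$, where $W_0$ is the spectrum of a chart of type $\tau$ in the geometric closed fiber and meets every orbit. This set is nonempty. It does not change under extension of the algebraically closed residue field, since there are finitely many $B$-orbits.

The restriction of $F$ to the small \'etale site of $S'$ is represented by an algebraic space $F'$ \'etale over $S'$. By what we have just seen, the natural map $F'\to F$ is bijective on strictly henselian local rings. It is therefore an isomorphism. So $\coprod\Ch_\tau\to\Cone(X^0)$ is representable, \'etale and surjective. Now (1) follows from Proposition \ref{prop:ch} and \cite[Tag 04S6]{St}.

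\emph{Step 2: Affine embeddings.} An affine embedding is simple. If $C$ is a chart with $I=\Delta$, then $X_C=\Spec C$, because the fibers of $\Spec C$ are $G$-stable by Lemma \ref{lem:type}(2). Conversely, by Proposition \ref{prop:key}, a simple embedding has this form \'etale locally near any affine fiber. So the affine embeddings form the union of the images of the $\Ch_\tau$ with $I=\Delta$. These map by \'etale monomorphisms, that is, by open immersions.

Over a discrete valuation ring we have $C=C_\eta\cap R$, so the union is separated. A separated, locally quasi-finite algebraic space over a scheme is a scheme \cite[Tag 03XX]{St}. This proves (2).

\emph{Step 3: The fan of an embedding.} By Proposition \ref{prop:key}, each colored cone of $X_{\bar s}$ has a unique lift in $\fF(X)_{\bar s}$, which gives (a). These lifts extend to \'etale neighborhoods of $\bar s$. As $X$ is quasi-compact, the images of finitely many of the resulting $X_{c_i}$ cover $X$. If an orbit of $X_{\bar s}$ lies in $X_{c_i}$, then its lift is a face of a germ of $c_i$, by uniqueness. This gives (b).

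\emph{Step 4: The embedding of a fan.} Let $\fF$ be a colored fan, with sections $c_i$ as in (b). Put $S'=\coprod S_i$ and $\mathcal X=\coprod X_{c_i}$. The map $S'\to S$ is surjective. The space $p_1^*\mathcal X\wedge p_2^*\mathcal X$, formed over $S'\times_SS'$, is an \'etale equivalence relation on $\mathcal X$. Let $X$ be the quotient. It is a flat $G$-space of finite type that contains $X^0$, and each $X_{c_i}$ is open in $X_{S_i}$.

Let $c,c'\in\fF_{\bar s}$. By (a), a common face of $\bar c$ and $\bar c'$ has the same lift in $c$ and in $c'$. So the closed fiber of $X_c\wedge X_{c'}$ contains the embeddings of all the common faces. It is contained in $X_{\bar c}\wedge X_{\bar c'}$, which is their union. Hence $X_{\bar s}$ is the spherical variety of the colored fan $\{\bar c:c\in\fF_{\bar s}\}$. By Lemma \ref{lem:sep}, $X$ is separated, so it is an embedding.

We have $\fF\subset\fF(X)$, and the stalks have the same finite cardinalities. So $\fF=\fF(X)$. If we start from the fan of an embedding, the relation above is the fiber product of $\mathcal X$ with itself over that embedding, so we recover the embedding. This proves (3).

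\emph{Step 5: Morphisms.} An inclusion $C_{c'}\subset C_c$ extends the identity of $X^0$ to $\Spec C_c$, and hence by translation to $X_c$. These extensions glue and descend. Conversely, let $X\to X'$ be a morphism, and let $\bar c'$ be the cone of the image of the closed orbit of $X_{\bar c}$. Then $W_{\bar c}$ maps into $W_{\bar c'}$, so $C_{c'}\subset C_c$ modulo every $\fm^n$. Since $\O(B)/C_c$ is projective, $C_{c'}\subset C_c$.
\end{proof}

The definitions of $\Cone(X^0)$ and $\fF(X)$ involve no choices. The classification is therefore equivariant under the automorphisms of the pair $(G,X^0)$.

\section{Explicit forms of the classification}\label{sec:explicit}
In this section all types have $E=\ZZ$, with $h$ the indicator function of $\Gamma$. We write them as $\tau=(I,\Gamma)$. An algebra $C$ has this type when $\gr C$ equals
\[\bO_\tau=\textstyle\bigoplus_{\la\in\Gamma}\nabla_I(\la).\]
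If $\Gamma$ is saturated in the group it generates, then the fibers of $\bO_\tau$ are normal, being rings of $B_I^-$-invariants in $\O(P_I)\otimes k[\Gamma]$. The fibers of $C$ are then normal as well.

\subsection{Characteristic zero}
Let $S=\Spec A$ be a $\QQ$-scheme. By Lemma \ref{lem:type}, the types $(I,\Gamma)$ suffice to cover $\Cone(X^0)$. By Proposition \ref{prop:omega}, we may assume that $R$ has type $(I_0,\Lambda)$. In particular $R^U=A[\Lambda]$. Fix $\tau=(I,\Gamma)$ with $\Ch_\tau$ nonempty. Then $I\supset I_0$, the monoid $\Gamma$ is saturated and generates $\Lambda$, and $\bO_\tau[1/f_\tau]=\bO_{(I_0,\Lambda)}$.

For $\al\in\Delta\setminus I$, let $z_\al\in\O(U)$ be the function of weight $-\al$ with $\partial_\al z_\al=1$. Let $\mathcal A_\al$ be the set of $u\in R$ of weight $-\al$ with symbol $z_\al$. Equivalently, $\partial_\beta u=\delta_{\al\beta}$ for $\beta\in\Delta$. This set is a single point if $\al\notin\Lambda$, and a torsor under $Af_{-\al}$ if $\al\in\Lambda$. Applying the $\partial_\beta$, we see that for $u\in\mathcal A_\al$ and $\la\in\Lambda$,
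\begin{equation}\label{eq:ric}
\partial_{-\al}u+u^2\in R^U_{-2\al},\qquad
\partial_{-\al}f_\la-\langle\la,\al^\vee\rangle uf_\la\in R^U_{\la-\al}.
\end{equation}
Let $\al\in\Lambda$. If we replace $u$ by $u+af_{-\al}$, then $\partial_{-\al}u+u^2$ becomes $f_{-2\al}$ times a monic quadratic polynomial in $a$. So the equation
\[\partial_{-\al}u=-u^2\]
defines a finite flat cover $\mathcal Q_\al\to S$ of degree $2$ inside the affine line $\mathcal A_\al$.

We attach an element $u_\al\in\mathcal A_\al$ to each $\al\in\Delta\setminus I$, as follows.
\begin{enumerate}
\item[(i)] If $\al\notin\Lambda$ or $-\al\in\Gamma$, choose any $u_\al$.
\item[(ii)] Otherwise, suppose that some $\la\in\Gamma$ satisfies $\la-\al\notin\Gamma$ and $\langle\la,\al^\vee\rangle\ne0$. Choose one, and put $u_\al=\partial_{-\al}f_\la/(\langle\la,\al^\vee\rangle f_\la)$.
\item[(iii)] In the remaining case call $\al$ \emph{exceptional}, and let $u_\al$ be a variable point of $\mathcal Q_\al$.
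\end{enumerate}
Let $C(u)\subset R$ be the smallest $\fg$-stable subalgebra containing the $u_\al$ and the $f_\la$ with $\la\in\Gamma$.

\begin{theo}\label{thm:char0}
The map $u\mapsto C(u)$ identifies $\Ch_\tau$ with a closed subscheme of $\prod_{\al\ \mathrm{exceptional}}\mathcal Q_\al$. Its points over an $A$-algebra $A'$ are the $u$ with $C(u)^U=A'[\Gamma]$. If $\al$ is exceptional, then $\frac12\al^\vee|_\Lambda$ is the primitive generator of an extremal ray of the cone dual to $\Gamma$.
\end{theo}
\begin{proof}
\emph{Step 1: We always have $\gr C(u)\supset\bO_\tau$.} Regard $B$ as an open subset of $G/U^-$. This gives an action of $\fg$ on $\O(B)$, in which $\partial_{-\al}$ acts by an operator $\partial^0_{-\al}$ that is homogeneous of degree $1$. The difference $\partial_{-\al}-\partial^0_{-\al}\colon R\to\O(B)$ commutes with all $\partial_\beta$, $\beta\in\Delta$, so it does not raise the degree. Hence $\gr C(u)$ is stable under the new action. It contains $z_\al$ for $\al\notin I$ and $f_\la$ for $\la\in\Gamma$.

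Let $D$ be the $\fg$-stable subalgebra of $\O(B)$ generated by these elements. Choose a dominant $\chi$ with $\chi^\perp=I$. Since $\partial^0_{-\al}f_\chi=\langle\chi,\al^\vee\rangle z_\al f_\chi$ for all simple $\al$, the space $f_\chi D$ is $\fg$-stable. It therefore contains the irreducible module $\nabla(\chi)$. By \eqref{eq:loc}, $D$ contains $\nabla_I(0)$. It also contains the irreducible $M_I$-module generated by $f_\la$, so it contains $\nabla_I(\la)$. This proves the claim. The proof also gives expressions in the generators, independent of $u$, whose symbols form a basis of $\bO_\tau$.

\emph{Step 2: Every chart is some $C(u)$.} Let $C$ be a chart of type $\tau$. It meets every $\mathcal A_\al$ with $\al\notin I$. In case (i) it contains $\mathcal A_\al$. In the other cases it meets $\mathcal A_\al$ in a single element. By \eqref{eq:ric} and the equality $C^U=A'[\Gamma]$, this element is $u_\al$ in case (ii), and it lies in $\mathcal Q_\al$ in case (iii). So $C(u)\subset C$ for a unique $u$, and Step 1 gives equality. By the last remark of Step 1, the coordinates on $\Ch_\tau$ from Proposition \ref{prop:sub} are polynomials in $u$. So $C\mapsto u$ is a closed immersion.

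\emph{Step 3: The condition is sufficient.} Suppose that $C(u)^U=A'[\Gamma]$. Let $\al\in I$, let $g$ be one of the generators, with weight $\mu$, and put $n=\langle\mu,\al^\vee\rangle\ge0$. Then $\partial_{-\al}^{n+1}g$ is $U$-invariant, and its weight is not $I$-dominant. So it vanishes. The elements on which $\partial_{-\al}$ is nilpotent form a $\fg$-stable subalgebra, so $\partial_{-\al}$ is locally nilpotent on $C(u)$. Thus $C(u)$ is a $P_I$-module. Lemma \ref{lem:upper} and Step 1 give $\gr C(u)=\bO_\tau$. It follows that $C(u)$ has normal fibers and that $C(u)[1/f_\tau]=R$.

\emph{Step 4: Exceptional roots.} If $\al$ is exceptional, then $v(\al)>0$ for the primitive generator $v$ of some extremal ray of the dual cone. Every $\la\in\Gamma$ with $v(\la)<v(\al)$ is killed by $\al^\vee$. Taking $\la$ in the facet $v=0$ shows that $\al^\vee|_\Lambda$ is a nonzero multiple of $v$. There is $\la\in\Gamma$ with $v(\la)=1$, so $v(\al)=1$. Hence $\al^\vee|_\Lambda=2v$.
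\end{proof}

If no simple root $\al\in\Lambda$ has $\al^\vee|_\Lambda\in2\Lambda^\vee$, then every $\Ch_\tau$ is a closed subscheme of $S$. In that case an embedding is determined by the colored fans of its fibers. Exceptional roots never occur for $I=\Delta$. This gives, in characteristic zero, an extension of \cite[Corollary 5.6]{Chi} to all spherical spaces.

\begin{cor}\label{cor:normal}
Let $S$ be a normal integral $\QQ$-scheme with generic point $\eta$. Every affine embedding of $X^0_\eta$ extends uniquely to an affine embedding of $X^0$.
\end{cor}
\begin{proof}
\'Etale locally, the scheme of affine embeddings is the disjoint union of the closed subschemes $\Ch_{(\Delta,\Gamma)}$ of the base. An affine scheme \'etale over $S$ is a finite disjoint union of integral schemes. So a section over $\eta$ extends uniquely \'etale locally, and the extensions descend.
\end{proof}

\subsection{Good reduction}
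\begin{defi}
We say that $X^0$ has \emph{good reduction} if, \'etale locally on $S$, the pair $(G,X^0)$ is the base change of a pair of the following kind. The base is a field or Dedekind domain $\fo$ of characteristic zero, the group is split, and $\Omega(\fo)\ne\varnothing$. All geometric fibers have the same $\Lambda$ and the same $\V$. There are $B$-stable relative effective Cartier divisors $D_1,\dots,D_r$ whose geometric fibers are the colors, each occurring once.
\end{defi}

Note that $S$ itself may have any characteristic. We also consider the following condition on the geometric fibers:
\begin{equation}\label{eq:R}
v(\beta)\le0\quad\text{for every }v\in\V\text{ and every positive root }\beta\in\Lambda.
\end{equation}
It holds if $\Lambda$ contains no root. It also holds if $\V$ is the image of the antidominant chamber, that is, for wavefront spaces.

\begin{theo}\label{thm:good}
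Let $X^0$ have good reduction over an arbitrary scheme $S$. Suppose that $S$ is reduced or that \eqref{eq:R} holds. Then the restriction of $\Cone(X^0)$ to the small \'etale site is represented by an \'etale locally constant scheme $\mathbf C$, whose geometric fibers are the sets of colored cones. Under \eqref{eq:R} we have $\Cone(X^0)=\mathbf C$. Moreover:
\begin{enumerate}
\item embeddings correspond bijectively to the open subschemes of $\mathbf C$ that are quasi-compact over $S$ and whose geometric fibers are colored fans;
\item a morphism between two embeddings exists if and only if it exists on every geometric fiber;
\item affine embeddings correspond to the sections of $\mathbf C$ whose values are affine colored cones.
\end{enumerate}
\end{theo}
\begin{proof}
We may assume that the pair comes from $\fo$, with generic point $\eta$. By a limit argument we may assume that $S$ is affine and of finite type over $\fo$. For $\la\in\Lambda$, the function $f_\la$ is a unit on $\Omega$, and its divisor is a combination of the $D_i$. So all geometric fibers have the same colored cones.

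\emph{Step 1: Every colored cone $c$ lifts to $\fo$.} The ring $\O(W_{c,\bar\eta})$ is Galois stable and has a type $\tau=(I,\Gamma)$. Let $C^c$ be its intersection with $\O(\Omega)$. We claim that $C^c$ has type $\tau$ and that its geometric fibers are the rings $\O(W_{c,k})$. To check this, we may replace $\fo$ by a trait with residue field $k$.

Let $f\in C^c$ have nonzero reduction $\bar f$. Then $\bar f$ is regular along the colors of $c$. Let $v$ be the valuation of a $G$-stable prime divisor of $X_c$. Choose an eigensection $s$ whose divisor is a large multiple of $\sum D_i$, and let $M$ be the $G$-module generated by $fs$. If $f_\la\bar s^n$ lies in the reduction of $M^n$, then a power of it lifts to an eigenvector of $\bigoplus M^n$. So $v(\la)\ge0$, by \eqref{eq:val} on the generic fiber. By \eqref{eq:val} on the closed fiber, $v(\bar f)\ge0$. Hence $\bar f\in\O(W_{c,k})$.

Each piece of $C^c$ is a saturated submodule of a piece of $\O(B)$, and it has the same rank as the corresponding piece of $\bO_\tau$. Its reduction injects into the corresponding piece of $\O(W_{c,k})$. The latter has at most this dimension by Lemma \ref{lem:upper}, since $W_{c,k}$ is $P_I$-stable. So we have equality for every piece, and the claim follows. Thus $C^c\in\Ch_\tau(\fo)$. Taking $c=0$, we see that $R$ has a type $(I_0,\Lambda)$.

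\emph{Step 2: The lift of a ray is unique.} Let $A$ be a strictly henselian noetherian local $\fo$-algebra. Let $c$ be a ray without colors, with primitive generator $v\in\V$. Here $I=I_0$ and $\Gamma=\{\la\in\Lambda:v(\la)\ge0\}$. The algebra $\bO_\tau$ is a polynomial ring over $\ZZ[\Gamma]$, with one variable of weight $-\beta$ and degree $\hgt\beta$ for each positive root $\beta$ outside $M_{I_0}$. Let $C\in\Ch_\tau(A)$ lift $c$, and put $C'=C^c_A$.

Assume \eqref{eq:R}. The algebra $C$ is generated by $A[\Gamma]$ and by lifts $p_\beta$ of the variables. We show by induction on the height that $p_\beta\in C'$. By the induction hypothesis, all elements of $C$ of degree $<\hgt\beta$ lie in $C'$. So the class of $p_\beta$ in $R_A/C'$ is $U$-invariant. If it is nonzero, it has a representative of weight $-\beta$ whose symbol is a nonzero element of $\bigoplus_{\la\in\Lambda\setminus\Gamma}\nabla_{I_0}(\la)$. If this representative had positive degree, applying $\Dist(U)$ would give a nonzero multiple of some $f_\la$, $\la\notin\Gamma$, in $C'$. So it has degree $0$, and $-\beta\in\Lambda\setminus\Gamma$. This contradicts \eqref{eq:R}. Hence $C\subset C'$, and equality follows by comparing graded rings.

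Assume instead that $A$ is reduced, and let $\kappa$ be an algebraic closure of the residue field at a minimal prime $\mathfrak p$. Since $C_\kappa$ is a polynomial ring over $\kappa[\Gamma]$, the complement of $\Omega_\kappa$ in its spectrum is a single prime divisor, whose valuation restricts to $v$ on $\Lambda$. If this divisor is $G$-stable, then $C_\kappa=C'_\kappa$. Otherwise it is a color $D_{i,\kappa}$. Then the elements of $C$ are regular along $D_i$ over $A/\mathfrak p$, and hence along $D_{i,k}$ in the closed fiber. This is impossible, because $D_{i,k}$ is a component of the complement of the affine open $W_{c,k}$. So the map from $C$ to the projective module $R_A/C'$ vanishes at all minimal primes. Again $C=C'$.

\emph{Step 3: The lift of any cone is unique.} Let $C$ lift $c$. By Step 2, $C$ and $C^c_A$ have the same faces at the $G$-stable prime divisors. So, modulo $\fm^n$, their spectra have the same local rings at all points of codimension at most one, inside the local ring of $\Omega$ at its generic point. Both rings are flat over an Artin ring with normal fiber, so they satisfy $(S_2)$, and they coincide. As this holds for all $n$, we get $C=C^c_A$.

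\emph{Step 4: Conclusion.} By Steps 1 and 3, the sections $X_{C^c}$ identify $\Cone(X^0)$ with the constant sheaf of colored cones on the small \'etale site. Under \eqref{eq:R} this holds after every base change. Subsheaves are open subschemes of $\mathbf C$, and condition (b) is quasi-compactness. So (1) follows from Theorem \ref{thm:main}(3). An inclusion $C^{c'}\subset C^c$ can be checked at $\eta$, where it is a combinatorial condition. So (2) follows from Theorem \ref{thm:main}(4). Finally, (3) follows from Theorem \ref{thm:main}(2).
\end{proof}

\section{Some examples}\label{sec:examples}
\subsection{Reductive monoids}
Let $H$ be a reductive group scheme over any scheme $S$. Take $G=H\times H$ and $X^0=H$. \'Etale locally this pair comes from $\ZZ$. In every characteristic, $\Lambda$ is the antidiagonal copy of the weight lattice of $H$, the cone $\V$ is the antidominant chamber, and the colors are the Schubert divisors \cite[\S4]{Ri}. So $X^0$ has good reduction. Condition \eqref{eq:R} holds because $\Lambda$ contains no root of $G$.

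A rigidified reductive monoid with unit group $H$ is an affine embedding. Conversely, let $X$ be an affine embedding. Locally on $S$ the quotient $\O(H)/\O(X)$ is flat, so
\[\O(X)\otimes\O(X)=(\O(X)\otimes\O(H))\cap(\O(H)\otimes\O(X)).\]
As in \cite[Proposition 1]{Ri}, the two actions of $H$ then extend the multiplication to $X$, and the unit group is $H$. Over an algebraically closed field these monoids are classified by the Weyl cones \cite[Proposition 5.1]{Chi}. Theorem \ref{thm:good}(2),(3) therefore gives the isomorphism of sheaves of posets in \cite[Theorem 5.3]{Chi}.

\subsection{A family of quadrics}\label{sec:quadric}
Let $S=\Spec\QQ[t]$ and $G=\mathrm{SL}_2$. In the adjoint representation, take
\[X^0=\{z^2-xy=t\}\setminus\{x=y=z=0\}.\]
The fibers are $\mathrm{SL}_2/T$ geometrically for $t\ne0$, and $\mathrm{SL}_2/\mu_2U$ for $t=0$. We have $R=\QQ[t][x^{\pm1},z]$ and $\Lambda=\ZZ\al$, where $x$ has weight $\al$. On $R$,
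\[\partial_\al=x\frac{\partial}{\partial z},\qquad
\partial_{-\al}=2z\frac{\partial}{\partial x}+\frac{z^2-t}{x}\frac{\partial}{\partial z}.\]
The root $\al$ is exceptional for $\tau=(\varnothing,\NN\al)$. The points of $\mathcal A_\al$ are the functions $u=(z-a)/x$, and
\[\partial_{-\al}u+u^2=(a^2-t)x^{-2},\qquad\partial_{-\al}x=2(xu+a).\]
So $\Ch_\tau=\mathcal Q_\al=\{a^2=t\}$, and $C(u)$ is the polynomial ring in $x$ and $u$. The fiber of $X_{C(u)}$ is $X^0_t$ for $t\ne0$. For $t=0$ it is the blow-up of the quadric cone at its vertex, whose colored cone is $c=(\QQ_{\ge0}\al^\vee,\varnothing)$. Proposition \ref{prop:key} has the following consequences.
\begin{enumerate}
\item Over $\overline\QQ[[t]]$, no embedding has $c$ in the fan of its closed fiber.
\item Over $\overline\QQ[[a]]$, with $t=a^2$, there are two non-isomorphic embeddings with the same colored fan in every fiber. They are the two sides of the Atiyah flop.
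\item Over $\overline\QQ[\epsilon]/(\epsilon^2)$, with $t=0$, the values $a\in\overline\QQ\epsilon$ give infinitely many non-isomorphic embeddings of a constant homogeneous space, all with the same fan. This space has good reduction, so \eqref{eq:R} cannot be dropped from Theorem \ref{thm:good}.
\end{enumerate}
Finally, the image of $\Ch_\tau$ in $\Cone(X^0)$ is the quotient of the $a$-line by the \'etale relation $a\sim-a$ for $a\ne0$. This algebraic space is not a scheme \cite{Ar}. In Theorem \ref{thm:main}(1), one therefore cannot ask that $\Cone(X^0)$ be a scheme, or that it be separated or unramified over $S$.

\end{document}
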